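# The Exact Rate of Clustering in Strassen's Law for Gaussian Measures on Banach Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the almost sure rate, constant included, at which Gaussian vectors cluster at the unit ball of their Cameron–Martin space. The result holds for every infinite-dimensional centered Gaussian measure on a separable Banach space. One normalization governs both Strassen's law of the iterated logarithm and the Hausdorff distance between a Gaussian polytope and its limit shape. We evaluate it explicitly for all Hilbert norms, and we identify the constant for Brownian motion in Hölder norms. We also show that the constant, unlike the order of magnitude, is not determined by the asymptotics of the small ball function.

**Keywords:** Strassen's law, clustering rate, Gaussian polytope, Wills functional, small ball probability

**MSC2020:** 60F15, 60G15, 60B11, 52A39

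## 1 Introduction

This paper gives the exact rate of convergence in Strassen's law for an arbitrary infinite-dimensional Gaussian measure and an arbitrary separable norm. As far as we know, this rate had been identified only up to multiplicative constants.

We first recall the classical results. Let $W$ be a Brownian motion, let $K$ be the unit ball of its Cameron–Martin space on $[0,1]$, and write $\log_2\tau=\log\log\tau$. Strassen [21] proved that
$$Z_\tau:=\frac{W(\tau\,\cdot)}{\sqrt{2\tau\log_2\tau}}$$
approaches $K$ as $\tau\to\infty$. The study of the speed began with Bolthausen [3]. Grill [10] and Talagrand [22] found its order in the uniform norm:
$$0<\limsup_{\tau\to\infty}\,(\log_2\tau)^{2/3}\operatorname{dist}(Z_\tau,K)<\infty\quad\text{a.s.}$$
See also [18, Section 7.1].

The general problem concerns independent vectors $X_1,X_2,\dots$ with a centered Gaussian law $\mu$ on a Banach space. Let $K$ be the Cameron–Martin ball of $\mu$, and put $\lambda_n=\sqrt{2\log n}$. Goodman [8] proved that the Hausdorff distance between $\{X_1,\dots,X_n\}$ and $\lambda_nK$ tends to zero; see Davydov [7] for convex hulls. Goodman and Kuelbs [9] bounded the clustering rate from above for several classes of processes. The closest result to ours is due to Talagrand [23]. He proved two-sided estimates for the measure of enlargements of $\lambda K$. From these he deduced, in a very general setting, that the order of the rate depends only on the small ball function
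$$\phi(\varepsilon):=-\log\mu\{x:\|x\|\le\varepsilon\}.$$

These results leave the constant open. It cannot be read off from the asymptotics of $\phi$. In Section 6.4 we construct two measures with the same weak variance and asymptotically equal small ball functions, whose rates differ by a factor close to $2$.

We express the rate through the Wills functional instead. Formula (2.3) defines a deterministic function $\rho$, and Theorem 2.3 shows that, almost surely,
$$d_H\big(\operatorname{conv}\{X_1,\dots,X_n\},\lambda_nK\big)\sim\rho(\lambda_n),\qquad \limsup_{n\to\infty}\frac{\operatorname{dist}(X_n,\lambda_nK)}{\rho(\lambda_n)}=1 .$$
Here $d_H$ is the Hausdorff distance. No regularity of $\mu$ is assumed. The same function gives the exact rate in Strassen's law. Theorem 2.4 evaluates $\rho$ in a class of spaces that includes Hilbert spaces and little Hölder spaces. For instance,
$$\limsup_{\tau\to\infty}\,(\log_2\tau)^{2/3}\operatorname{dist}_{L^2}(Z_\tau,K)=\frac{\sqrt3}{4}\Big(\frac2\pi\Big)^{1/3}\quad\text{a.s.}\tag{1.1}$$
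We obtain analogous constants for fractional Brownian motion, the Brownian sheet and the empirical process.

The Gaussian form of the Wills functional, and its use for upper bounds on Gaussian suprema, go back to Tsirelson [24] and Vitale [25]. Mourtada has related it to metric complexity [19] and to small ball probabilities [20]. Our main step is Theorem 4.1. It shows that, for a dual ball with a Euclidean ball removed, the upper bound given by the Wills functional is sharp at the scale of the clustering rate.

Section 2 states the results and Section 3 collects auxiliary facts. Section 4 proves the threshold theorem, from which Section 5 derives the main result. Section 6 contains the examples. The appendix proves a comparison with small ball probabilities, which is used only for Corollary 2.7.

## 2 Setup and the Main Result

### 2.1 Basic Setup

Throughout, $(B,\|\cdot\|)$ is an infinite-dimensional real separable Banach space, and $X$ is a centered Gaussian vector in $B$ whose law $\mu$ has full support. A measure with smaller, infinite-dimensional support is covered by restricting to that support.

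Besides the dual norm $\|\xi\|$, the space $B^*$ carries the inner product $\langle\xi,\eta\rangle=\mathbb E\,\xi(X)\eta(X)$, with norm $|\xi|$. Put
$$A:=\{\xi\in B^*:\|\xi\|\le1\},\qquad \sigma:=\max_{\xi\in A}|\xi| .$$
The weak* topology on $A$ is compact and metrizable. By dominated convergence and compactness, it coincides with the topology of $|\cdot|$.

The Cameron–Martin ball $K$ is compact and convex, with support function $|\xi|$. By the Hahn–Banach theorem,
$$D_\lambda(x):=\operatorname{dist}(x,\lambda K)=\sup_{\xi\in A}\big(\xi(x)-\lambda|\xi|\big).\tag{2.1}$$

For a nonempty norm-bounded set $T\subset B^*$, define
$$M_T(x):=\sup_{\xi\in T}\Big(\xi(x)-\tfrac12|\xi|^2\Big),\qquad \mathcal W(T):=\mathbb E\,e^{M_T(X)},\qquad w(t):=\log\mathcal W(tA).\tag{2.2}$$
The number $\mathcal W(T)$ is the *Wills functional* of $T$. Our normalizing function is
$$\rho(\lambda):=\sup_{s\ge\lambda/\sigma}\frac{\log\mathcal W(T_{\lambda,s})}{s},\qquad T_{\lambda,s}:=\{\xi\in B^*:\ \|\xi\|\le s,\ |\xi|\ge\lambda\}.\tag{2.3}$$
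Multiplying the norm of $B$ by a constant multiplies $\sigma$, $D_\lambda$ and $\rho$ by that constant. **We therefore take $\sigma=1$ unless stated otherwise.**

Let $\Phi$ be the standard normal distribution function. We use three standard facts [16, 17].

- **(G1) Isoperimetry.** For closed $E\subset B$ and $t\ge0$, we have $\Phi^{-1}(\mu(E+tK))\ge\Phi^{-1}(\mu(E))+t$.
- **(G2) Concentration.** Let $S$ be an a.s. finite supremum of countably many centered, jointly Gaussian variables with variances at most $v$. Then $\mathbb Ee^{a(S-\mathbb ES)}\le e^{a^2v/2}$ for $a\ge0$.
- **(G3) Sudakov's inequality.** The space $(A,|\cdot|)$ has an $\varepsilon$-net of cardinality at most $\exp(C\varepsilon^{-2})$, where $C$ depends only on $\mu$.

### 2.2 Assumptions and Preliminaries

Strassen's law concerns a process in logarithmic time, such as $Y_u=e^{-u/2}W(e^u\,\cdot)$. We treat the following class.

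**Assumption 2.1.** The process $(Y_u)_{u\ge0}$ is a continuous, centered, $B$-valued Gaussian process, and each $Y_u$ has law $\mu$. There are $C,\beta>0$ such that

1. $\mathbb E\|Y_u-Y_v\|\le C|u-v|^\beta$ whenever $|u-v|\le1$;
2. $|\mathbb E\,\xi(Y_u)\eta(Y_v)|\le Ce^{-\beta|u-v|}$ for all $u,v\ge0$ and $\xi,\eta\in A$.

The assumption is checked for the usual examples in Section 6. The next proposition is proved in Section 3.1.

**Proposition 2.2.** *The function $\rho$ is nonincreasing, and $\lambda\rho(\lambda)$ is nondecreasing. For all $\lambda,t>0$,*
$$\frac{w(t)-\log2}{\lambda+t}\le\frac{\log\mathcal W(T_{\lambda,\lambda+t})}{\lambda+t}\le\rho(\lambda)\le\frac{w(\lambda)}{\lambda}.\tag{2.4}$$
*Moreover,*
$$\lambda\rho(\lambda)/\log\lambda\to\infty\qquad\text{as }\lambda\to\infty.\tag{2.5}$$

### 2.3 Main Result

For real $u>1$, put $\lambda_u=\sqrt{2\log u}$.

**Theorem 2.3.**

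*(i) Let $X_1,X_2,\dots$ be independent with law $\mu$. Then, almost surely,*
$$\lim_{n\to\infty}\frac{d_H(\operatorname{conv}\{X_1,\dots,X_n\},\lambda_nK)}{\rho(\lambda_n)}=\lim_{n\to\infty}\frac{\max_{i\le n}D_{\lambda_n}(X_i)}{\rho(\lambda_n)}=\limsup_{n\to\infty}\frac{D_{\lambda_n}(X_n)}{\rho(\lambda_n)}=1 .$$

*(ii) Under Assumption 2.1, almost surely,*
$$\lim_{u\to\infty}\frac{\sup_{v\le u}D_{\lambda_u}(Y_v)}{\rho(\lambda_u)}=\limsup_{u\to\infty}\frac{D_{\lambda_u}(Y_u)}{\rho(\lambda_u)}=1 .$$

To evaluate $\rho$, let $1\le q<\infty$ and $N_q(a,b)=(a^q+b^q)^{1/q}$. Following Kalton and Werner [13], we say that $B$ has *property $(m_q^*)$* if
$$\|\eta+\zeta_n\|-N_q(\|\eta\|,\|\zeta_n\|)\to0\tag{2.6}$$
for every $\eta\in B^*$ and every weak* null sequence $(\zeta_n)$ in $B^*$. This holds with $q=2$ for Hilbert spaces, with $q=p/(p-1)$ for $\ell^p$ when $1<p<\infty$, and with $q=1$ for $c_0$.

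**Theorem 2.4.** *The following equivalences hold as $\lambda\to\infty$.*

*(i) If $B$ has property $(m_q^*)$, then*
$$\rho(\lambda)\sim\tilde\rho(\lambda):=\sup_{t>0}\frac{w(t)}{N_q(\lambda,t)} .$$

*(ii) Let $B$ be a Hilbert space, and let $\sigma_1^2\ge\sigma_2^2\ge\cdots$ be the eigenvalues of the covariance of $\mu$. Here $\sigma=\sigma_1$ is arbitrary. Then*
$$\rho(\lambda)^2\sim\sup_{a>0}\Big(\frac1a\sum_{k}\log(1+a\sigma_k^2)-\frac{\lambda^2}{a^2\sigma_1^2}\Big).\tag{2.7}$$

*(iii) Let $B$ have property $(m_1^*)$, and let $I_\varepsilon(x)$ be the least squared Cameron–Martin norm of a vector within distance $\varepsilon$ of $x$. Then*
$$\rho(\lambda)\sim\inf\big\{\varepsilon>0:\ \log\mathbb E\,e^{I_\varepsilon(X)/2}\le\lambda\varepsilon\big\}.$$

### 2.4 Comments on the Main Result

**Remark 2.5 (The role of infinite dimension).** In Theorem 2.3, infinite dimension enters through (2.5). It makes powers of $\lambda$ negligible against $e^{c\lambda\rho(\lambda)}$ for every $c>0$. This is why sequences and continuous-time processes have the same constant.

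**Remark 2.6 (Scope of the evaluation).** Theorem 2.3 applies to every norm, including the uniform norm. The space $C[0,1]$ does not have property $(m_q^*)$, and we do not evaluate $\rho$ in closed form for Wiener measure in that space.

### 2.5 Connection with Small Ball Probabilities

The function $\phi$ is finite, convex and nonincreasing on $(0,\infty)$, and $\phi(0+)=\infty$. Hence the equation $\phi(\varepsilon)=\lambda\varepsilon$ has a unique solution $\varepsilon(\lambda)$. The following corollary recovers the principle of [23], with numerical constants and for every $\mu$.

**Corollary 2.7.** *We always have*
$$\frac13\le\liminf_{\lambda\to\infty}\frac{\rho(\lambda)}{\varepsilon(\lambda)}\le\limsup_{\lambda\to\infty}\frac{\rho(\lambda)}{\varepsilon(\lambda)}\le2 .$$
*If $\phi$ is slowly varying at $0$, then $\rho(\lambda)\sim\varepsilon(\lambda)$.*

## 3 Auxiliaries

Fix a weak* dense sequence $(\xi_i)$ in $A$, and let $A_m=\operatorname{conv}\{\pm\xi_1,\dots,\pm\xi_m\}$.

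### 3.1 Properties of the Wills Functional

The following properties are known; see [1, 19, 25]. We include the short proofs.

**Lemma 3.1.** *Let $T,T'\subset B^*$ be nonempty and norm-bounded.*

*(i) We have $1\le\mathcal W(T)<\infty$ and $\mathcal W(T)\le\mathcal W(T\cup T')\le\mathcal W(T)+\mathcal W(T')$. Also, $\mathcal W(-T)=\mathcal W(T+\eta)=\mathcal W(T)$ for $\eta\in B^*$.*

*(ii) The function $c\mapsto\mathcal W(cT)$ is nondecreasing on $(0,\infty)$.*

*(iii) The function $w$ is concave, $w(0)=0$, and $w(t)/\log t\to\infty$.*

*Proof.* (i) Finiteness follows from (G2). With $h=\mathbb E[\eta(X)X]$, we have
$$M_{T+\eta}(x)=\eta(x)-\tfrac12|\eta|^2+M_T(x-h).$$
Translation invariance is therefore the Cameron–Martin formula. The other assertions are immediate.

Suppose now that $T$ lies in a $k$-dimensional subspace, identified with Euclidean $\mathbb R^k$ through $|\cdot|$. Completing the square gives
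$$\mathcal W(T)=(2\pi)^{-k/2}\int_{\mathbb R^k}e^{-d(y,T)^2/2}\,dy,\tag{3.1}$$
where $d$ is the Euclidean distance.

(ii) By weak* separability and monotone convergence, we may assume that $T$ is finite. Let $V_b$ be the Voronoi cell of $b\in T$, and let $\gamma_k$ be the standard Gaussian measure on $\mathbb R^k$. By (3.1),
$$\mathcal W(cT)=\sum_{b\in T}\gamma_k\big(c(V_b-b)\big).$$
Each set $V_b-b$ is convex and contains $0$, so each term is nondecreasing in $c$.

(iii) The function $(y,t)\mapsto d(y,tA_m)^2$ is convex for $t\ge0$. By (3.1) and Prékopa's theorem, $\log\mathcal W(tA_m)$ is concave in $t$. It increases to $w(t)$ as $m\to\infty$. Formula (3.1) also gives $e^{w(t)}\ge(2\pi)^{-k/2}t^k\operatorname{vol}_k(A_m)$, where $k=\dim A_m$. These dimensions are unbounded. ∎

*Proof of Proposition 2.2.* The sets $T_{\lambda,s}$ decrease in $\lambda$, so $\rho$ is nonincreasing. Since $T_{c\lambda,cs}=cT_{\lambda,s}$, Lemma 3.1(ii) shows that $\lambda\rho(\lambda)$ is nondecreasing. The last inequality in (2.4) holds because $T_{\lambda,s}\subset sA$ and $w(s)/s$ is nonincreasing.

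Choose $e\in A$ with $|e|=1$, and put $A^+=\{\xi\in A:\langle\xi,e\rangle\ge0\}$. Then
$$\lambda e+tA^+\subset T_{\lambda,\lambda+t},\qquad A=A^+\cup(-A^+).$$
Lemma 3.1(i) now gives the first inequality in (2.4). Taking $t=\lambda$ and using Lemma 3.1(iii) gives (2.5). ∎

### 3.2 A Covariance Bound

**Lemma 3.2.** *Let $Y,Y'$ be jointly Gaussian, each with law $\mu$. Let $\chi:\mathbb R\to[0,1]$ be $a$-Lipschitz. Then*
$$\big|\operatorname{Cov}\big(\chi(D_\lambda(Y)),\chi(D_\lambda(Y'))\big)\big|\le a^2\sup_{\xi,\eta\in A}|\mathbb E\,\xi(Y)\eta(Y')| .$$

*Proof.* Put $F(z)=\chi(\max_{i\le m}(z_i-\lambda|\xi_i|))$, $G=(\xi_i(Y))_{i\le m}$ and $G'=(\xi_i(Y'))_{i\le m}$. By (2.1) and bounded convergence, it suffices to bound $\operatorname{Cov}(F(G),F(G'))$.

The function $F$ is $a$-Lipschitz for the maximum norm. After mollification we may assume that it is smooth, with $\sum_i|\partial_iF|\le a$. Let $G''$ be a copy of $G'$ independent of $(G,G')$. The Gaussian interpolation formula reads
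$$\operatorname{Cov}(F(G),F(G'))=\int_0^1\sum_{i,j}\mathbb E[G_iG_j']\;\mathbb E\Big[\partial_iF(G)\,\partial_jF\big(\theta G'+\sqrt{1-\theta^2}\,G''\big)\Big]\,d\theta .$$
The bound follows. ∎

## 4 A Threshold Result for Enlarged Balls

The next theorem locates the value of $\varepsilon$ at which $\mathbb P(D_\lambda(X)>\varepsilon)$ crosses $e^{-\lambda^2/2}$.

**Theorem 4.1.** *Let $\delta\in(0,1)$ and $c=\delta/100$. For all sufficiently large $\lambda$,*
$$\mathbb P\big(D_\lambda(X)>(1+\delta)\rho(\lambda)\big)\le e^{-\lambda^2/2-c\lambda\rho(\lambda)},\tag{4.1}$$
$$\mathbb P\big(D_\lambda(X)>(1-\delta)\rho(\lambda)\big)\ge e^{-\lambda^2/2+c\lambda\rho(\lambda)}.\tag{4.2}$$

*Proof.* Step 1 proves (4.1), and Steps 2–4 prove (4.2).

**Step 1.** Write $\rho=\rho(\lambda)$ and $\varepsilon=(1+\delta)\rho$. If $D_\lambda(x)>\varepsilon$, then some nonzero $\xi\in A$ satisfies $\xi(x)>\lambda|\xi|+\varepsilon$. Put $s=\lambda/|\xi|\ge\lambda$. Then $s\xi\in T_{\lambda,s}$ and
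$$s\xi(x)-\tfrac12|s\xi|^2>\tfrac12\lambda^2+s\varepsilon .$$
Choose the integer $j\ge0$ with $\lambda+j\le s<\lambda+j+1$. It follows that
$$M_{T_{\lambda,\lambda+j+1}}(x)>\tfrac12\lambda^2+(\lambda+j)\varepsilon .$$
Markov's inequality and (2.3) give
$$\mathbb P(D_\lambda(X)>\varepsilon)\le\sum_{j\ge0}e^{-\lambda^2/2-(\lambda+j)\varepsilon+(\lambda+j+1)\rho}=e^{-\lambda^2/2-\delta\lambda\rho}\,\frac{e^{\rho}}{1-e^{-\delta\rho}} .$$
For large $\lambda$ we have $1/\lambda\le\rho\le\rho(1)$, so the last fraction is $O(\lambda)$. Now (2.5) yields (4.1).

**Step 2.** For the rest of the proof, put
$$\theta=\frac{\delta}{10},\qquad \nu=\frac{\lambda}{1-3\theta},\qquad \bar\rho=\rho(\nu).$$
Proposition 2.2 gives $\bar\rho\ge(1-3\theta)\rho(\lambda)$. We claim that, for large $\lambda$, there is $s\in[\nu,2\nu/\theta]$ with
$$\log\mathcal W(T_{\nu,s})\ge(1-\theta)s\bar\rho .\tag{4.3}$$

Choose $s_0\ge\nu$ with $\log\mathcal W(T_{\nu,s_0})\ge(1-\theta^2/2)s_0\bar\rho$, and put $t=\nu/\theta$. If $s_0\le t$, take $s=s_0$. Otherwise, concavity gives
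$$\frac{w(t)}{t}\ge\frac{w(s_0)}{s_0}\ge(1-\theta^2/2)\bar\rho .$$
In this case take $s=\nu+t=(1+\theta)t$. By (2.4), and since $t\bar\rho\to\infty$,
$$\log\mathcal W(T_{\nu,s})\ge w(t)-\log2\ge(1-\theta^2)t\bar\rho=(1-\theta)s\bar\rho .$$

**Step 3.** Write $T=T_{\nu,s}$ and $M=M_T(X)$. We locate the values of $M$ that contribute to $\mathbb Ee^M$. Put
$$u_0=\tfrac12(1-2\theta)\nu^2,\qquad u_1=3s^2 .$$
Since $|\xi|\ge\nu$ on $T$,
$$(1-\theta)M\le M_{(1-\theta)T}(X)-\tfrac12\theta(1-\theta)\nu^2 .$$
Lemma 3.1(ii) therefore gives
$$\mathbb E[e^M;M\le u_0]\le e^{\theta u_0}\,\mathbb Ee^{(1-\theta)M}\le e^{-\theta^2\nu^2/2}\,\mathcal W(T).$$
Also $M\le s\|X\|$, so (G2) gives
$$\mathbb E[e^M;M>u_1]\le e^{-u_1}\,\mathbb Ee^{2s\|X\|}\le e^{2s\mathbb E\|X\|-s^2}\to0 .$$
As $\mathcal W(T)\ge1$, we conclude that $\mathbb E[e^M;u_0<M\le u_1]\ge\mathcal W(T)/2$ for large $\lambda$.

Cover $(u_0,u_1]$ by at most $3s^2$ intervals of length one. For some $u\in[u_0,u_1]$ we obtain
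$$\mathbb P(M>u)\ge\frac{e^{-u-1}\,\mathcal W(T)}{6s^2}.\tag{4.4}$$
Put $\varepsilon=(1-2\theta)\bar\rho$, and define $r>0$ by $r^2/2=u-s\varepsilon$. Since $s\varepsilon=O(\nu)$, for large $\lambda$ we have $(1-3\theta)\nu^2\le r^2\le6s^2$. In particular,
$$\lambda\le r\le3s .$$

On the event $\{M>u\}$, some $\xi\in T$ satisfies
$$\xi(X)>\tfrac12|\xi|^2+\tfrac12r^2+s\varepsilon\ge r|\xi|+s\varepsilon .$$
Since $\xi/s\in A$, this implies $D_r(X)>\varepsilon$. Moreover, $\log s=o(s\bar\rho)$ by (2.5). Hence (4.3) and (4.4) give
$$\mathbb P(D_r(X)>\varepsilon)\ge e^{-r^2/2+\theta s\bar\rho/2}.\tag{4.5}$$

**Step 4.** We transfer (4.5) from $r$ to $\lambda$. Put $F(a)=\Phi^{-1}(\mathbb P(D_a(X)\le\varepsilon))$.

Suppose that $F(r)\ge0$. Then (4.5) and the bound $1-\Phi(x)\le e^{-x^2/2}$ give $F(r)^2\le r^2-\theta s\bar\rho$. Consequently,
$$F(r)\le r-\frac{\theta s\bar\rho}{2r}\le r-\frac{\theta\bar\rho}{6}.$$
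If $F(r)<0$, the bound $F(r)\le r-\theta\bar\rho/6$ is trivial for large $\lambda$.

Since $\{D_\lambda\le\varepsilon\}+(r-\lambda)K\subset\{D_r\le\varepsilon\}$, fact (G1) gives
$$F(\lambda)\le F(r)-(r-\lambda)\le\lambda-\theta\bar\rho/6 .$$
By the Gaussian tail estimate and (2.5), for large $\lambda$,
$$\mathbb P(D_\lambda(X)>\varepsilon)\ge\frac1{3\lambda}\,e^{-(\lambda-\theta\bar\rho/6)^2/2}\ge e^{-\lambda^2/2+\theta\lambda\bar\rho/7}.$$
Finally, $\varepsilon\ge(1-5\theta)\rho(\lambda)\ge(1-\delta)\rho(\lambda)$ and $\bar\rho\ge\frac7{10}\rho(\lambda)$. This proves (4.2). ∎

## 5 Proof of the Main Result

### 5.1 Proof of Theorem 2.3

Fix $\delta\in(0,1)$, and let $c$ be as in Theorem 4.1. Put
$$n_j=2^j,\qquad r_j=\lambda_{n_j},\qquad \rho_j=\rho(r_j),\qquad a_j=e^{cr_j\rho_j}.$$
By Proposition 2.2, $\rho_{j+1}/\rho_j\to1$, and $a_j$ grows faster than every power of $j$.

**Step 1: independent vectors.** By Theorem 4.1, for large $j$,
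$$\mathbb P\Big(\max_{i\le n_{j+1}}D_{r_j}(X_i)>(1+\delta)\rho_j\Big)\le\frac2{a_j},$$
$$\mathbb P\Big(\max_{n_{j-2}<i\le n_{j-1}}D_{r_j}(X_i)\le(1-\delta)\rho_j\Big)\le e^{-a_j/4}.$$
Both bounds are summable. Since $\delta$ is arbitrary, almost surely
$$\limsup_j\frac{\max_{i\le n_{j+1}}D_{r_j}(X_i)}{\rho_j}\le1\le\liminf_j\frac{\max_{n_{j-2}<i\le n_{j-1}}D_{r_j}(X_i)}{\rho_j}.\tag{5.1}$$

For $n_j\le n<n_{j+1}$ we have $D_{r_{j+1}}\le D_{\lambda_n}\le D_{r_j}$ and $\rho(\lambda_n)\sim\rho_j$. Thus (5.1) proves the assertion about the maximum, and shows that the limsup in (i) is at most $1$. For $n_{j-2}<i\le n_{j-1}$ we have $D_{\lambda_i}\ge D_{r_j}$ and $\rho(\lambda_i)\sim\rho_j$. Hence the limsup equals $1$.

**Step 2: the convex hull.** Comparing support functions shows that the Hausdorff distance in (i) is the larger of $\max_{i\le n}D_{\lambda_n}(X_i)$ and
$$J_n:=\sup_{\xi\in A}\Big(\lambda_n|\xi|-\max_{i\le n}\xi(X_i)\Big).$$
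It remains to prove that $\limsup J_n/\rho(\lambda_n)\le1$.

Write $\lambda=\lambda_n$, $\rho=\rho(\lambda)$ and $t=\lambda^2$. By (G3), $A$ has a $(1/t)$-net $\mathcal N$ with at most $e^{C\lambda^4}$ points. For $\eta\in\mathcal N$, put
$$G_\eta(x)=\sup\{(\eta-\xi)(x):\ \xi\in A,\ |\xi-\eta|\le1/t\}\ge0 .$$
Then $tG_\eta\le M_{t\eta-tA}+\frac12$. Jensen's inequality, Lemma 3.1(i) and (2.4) give, for large $n$ and uniformly in $\eta$,
$$\mathbb EG_\eta(X)\le\frac{w(t)+1/2}{t}\le(1+\delta)\rho .$$

Let $g=\eta(X)/|\eta|$. If $\eta=0$, use any nonzero functional to define $g$. Write $X=gh+X'$, where $h=\mathbb E[gX]$ and $X'$ is independent of $g$. Convexity gives $\mathbb EG_\eta(X')\le\mathbb EG_\eta(X)$. Since $|\zeta(h)|\le|\zeta|$ for every $\zeta\in B^*$, we also have $G_\eta(X)\le G_\eta(X')+|g|/t$.

Put $y=7\lambda^{-1}\log\lambda$, and consider the event
$$E_\eta=\{\lambda-y\le g\le\lambda\}\cap\{G_\eta(X')\le(1+2\delta)\rho\}.$$
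By independence and Markov's inequality, for some $c'>0$ and large $n$,
$$\mathbb P(E_\eta)\ge\frac\delta3\cdot\frac{\Phi'(\lambda-y+1/\lambda)}{\lambda}\ge\frac{c'\lambda^6}{n}.$$
On $E_\eta$, every $\xi\in A$ with $|\xi-\eta|\le1/t$ satisfies
$$\lambda|\xi|-\xi(X)\le\frac1\lambda+(\lambda-g)|\eta|+G_\eta(X)\le y+\frac2\lambda+(1+2\delta)\rho .$$
By (2.5), the right side is at most $(1+3\delta)\rho$ for large $n$.

Thus $J_n\le(1+3\delta)\rho$ as soon as every $E_\eta$ occurs for at least one of $X_1,\dots,X_n$. It follows that
$$\mathbb P\big(J_n>(1+3\delta)\rho\big)\le\exp(C\lambda_n^4-c'\lambda_n^6).$$
This is summable in $n$, which completes the proof of (i).

**Step 3: upper bound for the process.** As in Step 1, it suffices to prove (5.1) with $Y_v$ in place of $X_i$ and with suprema over real $v$.

Let $Q_k$ be the $(\beta/2)$-Hölder constant of $Y$ on $[k,k+1]$. Assumption 2.1(1), the equivalence of Gaussian moments and Kolmogorov's criterion give $\sup_k\mathbb EQ_k<\infty$. Each $Q_k$ is a supremum of countably many centered Gaussian variables with variances at most $\frac\pi2(\mathbb EQ_k)^2$. By (G2) and the Borel–Cantelli lemma,
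$$Q_k=O(\sqrt{\log k})\quad\text{a.s.}\tag{5.2}$$

Put $p_j=\lceil r_j^{4/\beta}\rceil$, and consider the multiples of $1/p_j$ in $[0,n_{j+1}]$. By (4.1), the probability that $D_{r_j}(Y_v)>(1+\delta)\rho_j$ at one of these points is at most $3p_j/a_j$. This is summable. By (5.2), the oscillation of $Y$ between neighboring points is $O(1/r_j)=o(\rho_j)$. Since $D_{r_j}$ is $1$-Lipschitz, the upper bound follows.

**Step 4: lower bound for the process.** Put $v_i=n_{j-2}+ir_j^3$ for integers $1\le i\le n_{j-2}/r_j^3$. Let $\chi$ vanish below $(1-\delta)\rho_j-1/r_j$, equal $1$ above $(1-\delta)\rho_j$, and be linear in between. Define
$$S_j=\sum_i\chi\big(D_{r_j}(Y_{v_i})\big).$$
For large $j$, estimate (4.2) gives $\mathbb ES_j\ge a_j/(8r_j^3)$. Lemma 3.2 and Assumption 2.1(2) give
$$\operatorname{Var}S_j\le\mathbb ES_j+Cn_j^2r_j^2e^{-\beta r_j^3}\le\mathbb ES_j+1 .$$
By Chebyshev's inequality, $\mathbb P(S_j=0)\le16r_j^3/a_j$, which is summable. Hence, almost surely, for every large $j$ some $v_i\in(n_{j-2},n_{j-1}]$ satisfies
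$$D_{r_j}(Y_{v_i})>(1-\delta)\rho_j-1/r_j .$$
This proves (ii). ∎

### 5.2 Proof of Theorem 2.4

**Step 1: part (i).** Fix $\theta\in(0,1)$ and $e\in A$ with $|e|=1$. Norm-bounded sequences with $|\zeta_n|\to0$ are weak* null. So (2.6) provides $\kappa\in(0,\theta)$ such that
$$\|e+\zeta\|\le N_q(1,\|\zeta\|)+\theta\qquad\text{whenever }\|\zeta\|\le2/\theta\text{ and }|\zeta|\le\kappa/\theta .\tag{5.3}$$
By (2.6) and compactness, there are $\eta_1,\dots,\eta_m\in A$ such that each $\xi\in A$ satisfies, for some $i$,
$$|\xi-\eta_i|\le\kappa,\qquad N_q(\|\eta_i\|,\|\xi-\eta_i\|)\le1+\theta .\tag{5.4}$$

Suppose that $s\xi\in T_{\lambda,s}$, and choose $i$ as in (5.4). Then $\|\eta_i\|\ge|\eta_i|\ge\lambda/s-\theta$, so
$$N_q(\lambda,\|s\xi-s\eta_i\|)\le(1+2\theta)s .$$
Thus $T_{\lambda,s}$ is covered by $m$ translates of $tA$, where $t$ is defined by $N_q(\lambda,t)=(1+2\theta)s$. Lemma 3.1(i) gives
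$$\rho(\lambda)\le(1+2\theta)\tilde\rho(\lambda)+\lambda^{-1}\log m .$$

For the converse, put
$$V=\{\zeta:\ \|\zeta\|\le1+\theta,\ |\zeta|\le\kappa,\ \langle\zeta,e\rangle\ge0\}.$$
By (5.4), the $2m$ sets $\eta_i\pm V$ cover $A$. Hence $\log\mathcal W(tV)\ge w(t)-\log(2m)$. If $t\le\lambda/\theta$, then (5.3) shows that $\lambda e+tV\subset T_{\lambda,s}$ with $s=(1+2\theta)N_q(\lambda,t)$. Therefore
$$w(t)-\log(2m)\le(1+2\theta)N_q(\lambda,t)\,\rho(\lambda).$$
If $t>\lambda/\theta$, the same inequality follows from (2.4). We obtain
$$\tilde\rho(\lambda)\le(1+2\theta)\rho(\lambda)+\lambda^{-1}\log(2m).$$
Since $\lambda\rho(\lambda)\to\infty$ and $\theta$ is arbitrary, (i) follows.

**Step 2: replacing the constraint by a penalty.** For $b>0$, define
$$\Lambda(b)=\log\mathbb E\exp\sup_{\xi\in B^*}\Big(\xi(X)-\tfrac12|\xi|^2-b\|\xi\|^q\Big),\qquad \Lambda_0(b)=\sup_{t\ge0}\big(w(t)-bt^q\big).$$
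For every $\theta>0$ there is a constant $C_\theta$ such that
$$\Lambda_0(b)\le\Lambda(b),\qquad \Lambda((1+\theta)b)\le\Lambda_0(b)+C_\theta .\tag{5.5}$$
The first inequality follows by restricting the supremum to $tA$. For the second, split $B^*$ into the shells $\{j\le b\|\xi\|^q<j+1\}$, $j\ge0$. The $j$th shell contributes at most $\exp(\Lambda_0(b)+j+1-(1+\theta)j)$ to the expectation, and we sum over $j$. This argument does not use $\sigma=1$.

**Step 3: part (ii).** By scaling, we may assume that $\sigma_1=1$. The identity $\varepsilon N=\inf_{b>0}(bN^2+\varepsilon^2/(4b))$ shows that $\tilde\rho(\lambda)\le\varepsilon$ exactly when $\Lambda_0(b)\le b\lambda^2+\varepsilon^2/(4b)$ for all $b>0$. Hence
$$\tilde\rho(\lambda)^2=\sup_{b>0}4b\big(\Lambda_0(b)-b\lambda^2\big)\le R(\lambda)^2:=\sup_{b>0}4b\big(\Lambda(b)-b\lambda^2\big).$$

Write $X=(\sigma_kg_k)$ in an eigenbasis, with independent standard normal $g_k$. With $b=1/(2a)$, coordinatewise maximization gives
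$$\Lambda(b)=\sum_k\log\mathbb E\exp\Big(\frac{g_k^2}{2}\cdot\frac{a\sigma_k^2}{1+a\sigma_k^2}\Big)=\frac12\sum_k\log(1+a\sigma_k^2).$$
Thus $R(\lambda)^2$ is the right side of (2.7).

Only those $b$ with $\Lambda(b)>b\lambda^2$ matter for $R(\lambda)$, and they tend to $0$ uniformly as $\lambda\to\infty$. Since $\Lambda_0(0+)=\infty$, estimate (5.5) gives, for such $b$ and large $\lambda$,
$$\Lambda(b)\le(1+\theta)\,\Lambda_0\big(b/(1+\theta)\big).$$
Hence $R(\lambda)\le(1+\theta)\tilde\rho(\lambda)$. Together with (i), this proves (ii).

**Step 4: part (iii).** Let $q=1$. Maximizing along rays and using (2.1), we find
$$\sup_{\xi\in B^*}\Big(\xi(x)-\tfrac12|\xi|^2-\varepsilon\|\xi\|\Big)=\frac12\sup_{\xi\ne0}\frac{(\xi(x)-\varepsilon\|\xi\|)_+^2}{|\xi|^2}=\frac12\inf\{r^2:D_r(x)\le\varepsilon\}.$$
The last expression is $I_\varepsilon(x)/2$. So $\Lambda(\varepsilon)=\log\mathbb Ee^{I_\varepsilon(X)/2}$.

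We have $\tilde\rho(\lambda)\le\varepsilon$ exactly when $\Lambda_0(\varepsilon)\le\lambda\varepsilon$. By (5.5), the infimum in (iii) is therefore at least $\tilde\rho=\tilde\rho(\lambda)$. For large $\lambda$ it is at most $(1+\theta)\tilde\rho$, because
$$\Lambda((1+\theta)\tilde\rho)\le\lambda\tilde\rho+C_\theta\le(1+\theta)\lambda\tilde\rho .$$
Together with (i), this proves (iii). ∎

### 5.3 Proof of Corollary 2.7

Put $L(t)=-\log\mathbb Ee^{-t\|X\|}$. Splitting the expectation at $\|X\|=x$ gives
$$\min\{tx,\phi(x)\}-\log2\le L(t)\le tx+\phi(x),\qquad t,x>0 .\tag{5.6}$$
By (2.4) and Lemma A.1 below, for each fixed $\theta>0$,
$$(1-o(1))\frac{L(\theta\lambda)}{(1+2\theta)\lambda}\le\rho(\lambda)\le\frac{L(\lambda)}{\lambda}.$$
Taking $\theta=1$ and $x=\varepsilon(\lambda)$ proves the first assertion.

Suppose that $\phi$ is slowly varying, and note that $\varepsilon(\lambda)\to0$. Apply (5.6) with $x=\theta\varepsilon(\lambda)$ and with $x=\varepsilon(\lambda)/\theta$. This gives, respectively,
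$$L(\lambda)\le(1+\theta+o(1))\lambda\varepsilon(\lambda),\qquad L(\theta\lambda)\ge(1-o(1))\lambda\varepsilon(\lambda).$$
Letting $\theta\to0$ completes the proof. ∎

## 6 Examples

In Sections 6.1 and 6.2 we do not normalize $\sigma$. All almost sure statements are understood as such without further mention.

### 6.1 Self-Similar Processes

Let $U$ be a continuous, centered, $H$-self-similar Gaussian field on $[0,\infty)^d$. Suppose that, for some $C,\gamma>0$, all $x,y\in[0,1]^d$ and all $\theta\in(0,1]$,
$$\mathbb E|U(x)-U(y)|^2\le C|x-y|^{2\gamma},\qquad |\mathbb E\,U(x)U(\theta y)|\le C\theta^{H+\gamma}.\tag{6.1}$$
Fractional Brownian motion satisfies (6.1) with $\gamma=\min(H,1-H)$. The Brownian sheet satisfies it with $H=d/2$ and $\gamma=1/2$.

The process $Y_u=e^{-Hu}U(e^u\,\cdot)$ then satisfies Assumption 2.1 in $C([0,1]^d)$, and hence in $L^p([0,1]^d)$ for $1\le p<\infty$. Indeed, for $v\le u$ and $\theta=e^{v-u}$, the pair $(Y_u,Y_v)$ has the law of $(U,\theta^{-H}U(\theta\,\cdot))$. Condition (1) holds because the $(\gamma/2)$-Hölder norm of $U$ on $[0,1]^d$ is integrable. Condition (2) follows by integrating the second bound in (6.1) against signed measures.

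Put $Z_\tau=U(\tau\,\cdot)/(\tau^H\sqrt{2\log_2\tau})$. If the law of $U$ on $[0,1]^d$ is infinite-dimensional, Theorem 2.3(ii) becomes
$$\limsup_{\tau\to\infty}\frac{\sqrt{2\log_2\tau}}{\rho(\sqrt{2\log_2\tau})}\operatorname{dist}(Z_\tau,K)=1 .\tag{6.2}$$

### 6.2 Explicit Constants in $L^2$

Write $\Delta(a)=\sum_k\log(1+a\sigma_k^2)$. Suppose that $\Delta(a)\sim\kappa a^\gamma$ as $a\to\infty$, with $0<\gamma<1$. Only large $a$ matter in (2.7), and maximization gives
$$\rho(\lambda)^2\sim\frac{(1+\gamma)\kappa}{2}\Big(\frac{(1-\gamma)\kappa\sigma_1^2}{2\lambda^2}\Big)^{\frac{1-\gamma}{1+\gamma}}.\tag{6.3}$$

*Brownian motion.* Here $\sigma_k^{-1}=\pi(k-\frac12)$, so $\Delta(a)=\log\cosh\sqrt a\sim\sqrt a$. Formulas (6.2) and (6.3) give (1.1).

*Fractional Brownian motion.* By Bronski [4],
$$\sigma_k^2\sim b_H(\pi k)^{-2H-1},\qquad b_H=\Gamma(2H+1)\sin(\pi H).$$
Hence (6.3) applies with $\gamma=1/(2H+1)$ and $\kappa=b_H^\gamma/\sin(\pi\gamma)$. We obtain
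$$\limsup_{\tau\to\infty}\,(2\log_2\tau)^{\frac{2H+1}{2H+2}}\operatorname{dist}_{L^2}(Z_\tau,K)=\Big(\frac{(H+1)\kappa}{2H+1}\Big)^{\frac12}\Big(\frac{H\kappa\sigma_1^2}{2H+1}\Big)^{\frac{H}{2H+2}} .$$

*The $d$-parameter Brownian sheet.* The numbers $\sigma_k^{-1}$ are the products $\prod_{i\le d}\pi(k_i-\frac12)$. By the usual divisor estimate, the number of them below $x$ is asymptotic to $x(\log x)^{d-1}/(\pi^d(d-1)!)$. Hence
$$\Delta(a)\sim\frac{\sqrt a\,(\log\sqrt a)^{d-1}}{\pi^{d-1}(d-1)!}.$$
The supremum in (2.7) is at least a constant times $\lambda^{-2/3}$. For each $\theta>0$ and large $\lambda$, the expression being maximized is negative when $a\le\lambda^{4/3-\theta}$, and is $o(\lambda^{-2/3})$ when $a\ge\lambda^{4/3+\theta}$. We may therefore replace $\log\sqrt a$ by $\frac23\log\lambda$. This yields
$$\limsup_{\tau\to\infty}\frac{(\log_2\tau)^{2/3}}{(\log\log_2\tau)^{2(d-1)/3}}\operatorname{dist}_{L^2}(Z_\tau,K)=\frac{\sqrt3}{4}\,\frac{(2/\pi)^{d/3}}{\big((3\pi)^{d-1}(d-1)!\big)^{2/3}} .$$

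*The empirical process.* Let $\alpha_n$ be the uniform empirical process, and let $K_0$ be the Cameron–Martin ball of the Brownian bridge. By [14], on a suitable probability space there is a Kiefer process $\mathbb K$ with
$$\|\alpha_n-n^{-1/2}\mathbb K(\cdot,n)\|_\infty=O(n^{-1/2}\log^2n).$$
The process $Y_u=e^{-u/2}\mathbb K(\cdot,e^u)$ has $\mathbb E\,\xi(Y_u)\eta(Y_v)=e^{-|u-v|/2}\langle\xi,\eta\rangle$, so it satisfies Assumption 2.1. By (5.2), restricting $u$ to the values $\log n$ does not change the limsup. Since $\sigma_k=1/(\pi k)$,
$$\limsup_{n\to\infty}\,(\log_2n)^{2/3}\operatorname{dist}_{L^2}\Big(\frac{\alpha_n}{\sqrt{2\log_2n}},K_0\Big)=\frac{\sqrt3}{4\pi^{1/3}} .$$

### 6.3 Brownian Motion in Hölder Norms

For a diagonal vector $X=(\sigma_kg_k)$ in $c_0$, we have $I_\varepsilon(X)=\sum_k(|g_k|-\varepsilon/\sigma_k)_+^2$. Hence
$$\log\mathbb Ee^{I_\varepsilon(X)/2}=\sum_k\psi(\varepsilon/\sigma_k),\qquad \psi(x):=\log\Big(2\Phi(x)-1+\frac{2\Phi'(x)}{x}\Big).\tag{6.4}$$
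The function $\psi$ is positive and decreasing. It grows logarithmically at $0$ and has Gaussian decay at infinity.

Now let $0<\alpha<1/2$. Let $B$ be the little $\alpha$-Hölder space on $[0,1]$, consisting of functions that vanish at $0$, with norm
$$\|f\|_\alpha=\sup_{x\ne y}\frac{|f(x)-f(y)|}{|x-y|^\alpha}.$$
Wiener measure on $B$ has $\sigma=1$.

This space has property $(m_1^*)$. By Kalton [12, Theorem 6.6], it is $(1+\theta)$-isomorphic to a subspace of $c_0$ for every $\theta>0$. So it suffices to treat subspaces of $c_0$. Extend $\eta+\zeta_n$ to $z_n\in\ell^1$ with the same norm. Along any subsequence on which $z_n\to z$ weak*, the limit $z$ extends $\eta$, and
$$\|z_n\|=\|z\|+\|z_n-z\|+o(1)\ge\|\eta\|+\|\zeta_n\|+o(1).$$
With the triangle inequality, this proves (2.6).

Assumption 2.1 holds for $Y_u=e^{-u/2}W(e^u\,\cdot)$. Continuity and condition (1) follow from Section 6.1 and the interpolation inequality
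$$\|f\|_\alpha\le(2\|f\|_\infty)^{1-\alpha/\alpha'}\|f\|_{\alpha'}^{\alpha/\alpha'},\qquad \alpha<\alpha'<\tfrac12 .$$
For $\xi\in A$ and $u\ge0$, we have $\mathbb E[\xi(Y_0)Y_u](x)=e^{-u/2}h(\min(e^ux,1))$ for some $h\in K$. This function has norm at most $e^{-(1/2-\alpha)u}$. By stationarity, condition (2) follows.

Let $\mathcal I_t$ be the least energy $\int_0^t(h')^2$ among functions $h$ for which $W-h$ has $\alpha$-Hölder constant at most $1$ on $[0,t]$. Restrict $h$ to two adjacent intervals and use the independence of increments. This shows that $\log\mathbb Ee^{\mathcal I_t/2}$ is superadditive in $t$. Hence the limit
$$\kappa_\alpha:=\lim_{t\to\infty}\frac1t\log\mathbb E\,e^{\mathcal I_t/2}$$
exists in $[0,\infty]$. By Brownian scaling, $I_\varepsilon(W)$ has the law of $\mathcal I_t$ with $t=\varepsilon^{-2/(1-2\alpha)}$.

By Ciesielski's theorem [5], $\|f\|_\alpha$ is equivalent to $\sup_kk^{\alpha-1/2}|c_k(f)|$, where $c_k(f)$ are the coefficients of $f$ in the integrated Haar basis. Comparison with (6.4) shows that $0<\kappa_\alpha<\infty$.

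Theorem 2.4(iii) now gives $\rho(\lambda)\sim(\kappa_\alpha/\lambda)^{(1-2\alpha)/(3-2\alpha)}$. By Theorem 2.3(ii),
$$\limsup_{\tau\to\infty}\,(2\log_2\tau)^{\frac{2-2\alpha}{3-2\alpha}}\operatorname{dist}_{\|\cdot\|_\alpha}(Z_\tau,K)=\kappa_\alpha^{\frac{1-2\alpha}{3-2\alpha}} .$$

### 6.4 Equal Small Ball Asymptotics with Different Constants

Fix $m\ge2$, and put $c_m=\sqrt{1-m^{-2}}$. Consider
$$X^{(0)}=(g_k/k)_{k\ge1}\in c_0,\qquad X^{(1)}=\big(c_mg_1,(g_k/k)_{k\ge m}\big)\in\mathbb R\oplus_1c_0 .$$
Both vectors have $\sigma=1$. Both small ball functions satisfy
$$\phi(\varepsilon)\sim\frac1\varepsilon\int_0^\infty-\log(2\Phi(x)-1)\,dx .$$
For the $c_0$ components, this is a Riemann sum. For the additional coordinate of $X^{(1)}$, a fixed fraction of the radius costs only $O(\log(1/\varepsilon))$, and that fraction can be arbitrarily small.

Put $\Psi=\int_0^\infty\psi$. By (6.4) and Theorem 2.4(iii),
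$$\rho^{(0)}(\lambda)\sim\sqrt{\Psi/\lambda}.$$

Let $\hat A$, $\hat w$ and $\hat\Lambda_0$ refer to the vector $(g_k/k)_{k\ge m}$ in $c_0$. By (5.5) and (6.4), $\hat\Lambda_0(b)\sim\Psi/b$ as $b\to0$. Since $\hat w$ is concave,
$$\hat w(t)=\inf_{b>0}\big(bt+\hat\Lambda_0(b)\big)\sim2\sqrt{\Psi t}.$$
For $X^{(1)}$ and $s=\lambda/c_m$, the set $T_{\lambda,s}$ contains $\{s\}\times s\hat A$. Thus $\rho^{(1)}(\lambda)\ge\hat w(s)/s$, and
$$\liminf_{\lambda\to\infty}\frac{\rho^{(1)}(\lambda)}{\rho^{(0)}(\lambda)}\ge2\sqrt{c_m}.$$
The right side exceeds $1$ for every $m\ge2$, and tends to $2$ as $m\to\infty$.

## Appendix A. Comparison with the Laplace Transform of the Norm

For the relation between the Wills functional and small ball probabilities, see Mourtada [20]. We prove here the form needed for the constants in Corollary 2.7. Recall that $L(t)=-\log\mathbb Ee^{-t\|X\|}$.

**Lemma A.1.** *We have $w(t)\le L(t)$ for all $t>0$, and $w(2t)\ge(1-o(1))L(t)$ as $t\to\infty$.*

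The proof uses four published results. Let $\omega_k$ be the volume of the Euclidean unit ball of $\mathbb R^k$.

- **(a)** Let $f$ be an even convex function on $\mathbb R^n$ with $0<\int e^{-f}<\infty$, and let $f^*$ be its Legendre transform. Then $\int e^{-f}\int e^{-f^*}\le(2\pi)^n$. This is Ball's inequality; see [2].
- **(b)** Let $T\subset\mathbb R^n$ be compact and convex, and let $G_k$ be a $k\times n$ standard Gaussian matrix. Then $\mathcal W(T)=1+\sum_{k=1}^n\mathbb E\operatorname{vol}_k(G_kT)/(k!\,\omega_k)$ [11, 24].
- **(c)** A symmetric convex body $C\subset\mathbb R^k$ and its polar satisfy $\operatorname{vol}(C)\operatorname{vol}(C^\circ)\ge\pi^k/k!$ [15].
- **(d)** For a symmetric convex set $C\subset\mathbb R^n$, the function $v\mapsto\gamma_n(e^vC)$ is log-concave [6].

*Proof.* Put $\|x\|_m=\max_{\xi\in A_m}\xi(x)$, so that $\|x\|_m\uparrow\|x\|$. We work in the span of $A_m$.

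The Legendre transform of $\frac12d(\cdot,tA_m)^2$ is $\frac12|z|^2+t\max_{\xi\in A_m}\langle\xi,z\rangle$. By (a) and (3.1),
$$\mathcal W(tA_m)\,\mathbb Ee^{-t\|X\|_m}\le1 .$$
Letting $m\to\infty$ gives $w\le L$. In particular, $L(t)/\log t\to\infty$.

Fix $k\ge1$, and take $m$ with $\dim A_m>k$. In polar coordinates,
$$\mathbb E\operatorname{vol}\big((G_kA_m)^\circ\big)=\omega_k\,\mathbb E\|X\|_m^{-k}<\infty .$$
Combine (b), (c), Jensen's inequality and the elementary bound $k!\,\omega_k^2\le(2\pi)^k$. This gives $e^{w(2t)}\ge t^k/(k!\,\mathbb E\|X\|_m^{-k})$. Let $m\to\infty$, and put $u=\log t$ and $\ell(v)=L(e^v)$. We obtain
$$e^{-w(2t)}\le k!\,t^{-k}\,\mathbb E\|X\|^{-k}=k\int_{\mathbb R}e^{k(v-u)-\ell(v)}\,dv .\tag{A.1}$$

By (d) and approximation, $v\mapsto\mathbb P(\|X\|\le e^v)$ is log-concave. Since
$$e^{-\ell(u)}=\int_{\mathbb R}e^{v-e^v}\,\mathbb P(\|X\|\le e^{v-u})\,dv,$$
Prékopa's theorem shows that $\ell$ is convex. As $\ell(u)/u\to\infty$, we have $p:=\ell'(u)\to\infty$. Moreover, $p=tL'(t)\le L(t)$, because $L$ is concave and $L(0)=0$.

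For large $t$, take $k=\lfloor p\rfloor-1$, so that $1\le p-k<2$. We use the tangent bound $\ell(v)\ge\ell(u)+p(v-u)$. It shows that the part of the integral in (A.1) over $v\ge0$ is at most $t^2e^{-\ell(u)}$. Since $\ell\ge0$, the part over $v<0$ is at most $e^{-ku}\le t^2e^{\ell(0)-\ell(u)}$. Therefore
$$w(2t)\ge L(t)-2\log t-\log L(t)-O(1)=(1-o(1))L(t).\qquad∎$$
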